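\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem*{dlem}{Disc Lemma}
\newtheorem*{ilem}{Integrality Lemma}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}

\title[Preperiodic points on hypersurfaces]{A uniform bound of optimal order for preperiodic points on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

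\begin{document}

\begin{abstract}
We show that a hypersurface of degree $D$ in $\PP^N$ contains at most $4d^{N-1}D^N$ preperiodic points of a generic endomorphism of degree $d$. This makes Fakhruddin's dynamical Manin--Mumford theorem uniform and explicit. The bound holds in every characteristic, and no endomorphism admits a smaller exponent of $D$. We obtain a bound of the same order for explicit endomorphisms defined over $\QQ$, and the sharp bound $d^{N-1}D^N$ for a $p$-adically open set of regular polynomial endomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $N,d\geq2$ and an algebraically closed field $\Omega$ of any characteristic. Our main result is the following.

\begin{theorem}\label{thm:generic}
Let $f\colon\PP^N\to\PP^N$ be a generic endomorphism of degree $d$ over $\Omega$. Then every hypersurface of degree $D$ in $\PP^N$ contains at most
\[
4\,d^{N-1}D^N
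\]
preperiodic points of $f$.
\end{theorem}

No hypersurface is excluded, and the hypersurface may depend on $f$.

An endomorphism $f$ of degree $d$ is given by a \emph{lift} $F=(F_0,\dots,F_N)$, a tuple of forms of degree $d$ in $X_0,\dots,X_N$ with no common zero in $\PP^N$. We call $f$ \emph{generic} if, once one coefficient of $F$ is scaled to be $1$, the others are algebraically independent over the prime field. Over $\CC$ this holds outside a countable union of hypersurfaces in the space of endomorphisms. A point $P\in\PP^N(\Omega)$ is \emph{preperiodic} if its orbit $\{f^k(P):k\geq0\}$ is finite. A polynomial map $\Aff^N\to\Aff^N$ is \emph{regular} if it extends to an endomorphism of $\PP^N$.

The dynamical Manin--Mumford problem \cite{Zh,GTZ} asks which subvarieties contain a Zariski dense set of preperiodic points. For a generic endomorphism in characteristic zero, Fakhruddin \cite[Theorem 1.3]{F2} proved that each proper subvariety contains only finitely many. The uniform problem is to bound their number in terms of the degree of the subvariety. It is raised by Gauthier and Taflin \cite{GT}, who note that uniform results for general endomorphisms of projective space are out of reach of their methods. For polynomial maps they propose the following statement.

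\begin{conj}[{\cite[Conjecture 1.6]{GT}}]\label{conj}
For every $D\geq1$ there are an integer $B$ and a dense Zariski open set $U_D$ of regular polynomial endomorphisms of $\Aff^N$ of degree $d$ such that, for $f\in U_D$, every proper subvariety of $\Aff^N$ of degree $D$ contains at most $B$ preperiodic points of $f$.
\end{conj}

Theorem~\ref{thm:generic} solves the uniform problem for generic endomorphisms of $\PP^N$. It also gives the correct order of growth in each codimension.

\begin{corollary}\label{cor:codim}
Let $f$ be as in Theorem~\ref{thm:generic}, and let $Y\subset\PP^N$ be a reduced subvariety of pure codimension $c\geq1$ and degree $\delta$. Then $Y$ contains at most $4\,d^{N-1}N^N\delta^{N/c}$ preperiodic points of $f$.
\end{corollary}

\begin{example}\label{ex:lower}
The periodic points of any endomorphism $f$ of degree $d$ are Zariski dense \cite[Theorem 5.1]{F1}, and any $\binom{D+N}{N}-1\geq D^N/N!$ of them lie on a hypersurface of degree $D$. Hence no endomorphism satisfies a bound with an exponent smaller than $N$.

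Now suppose that the characteristic is zero, and choose $N$ preperiodic points outside the branch locus of $f^k$. A hyperplane through them pulls back under $f^k$ to a hypersurface of degree $D=d^k$ with at least $ND^N$ preperiodic points. A linear space of codimension $c$ through one of them pulls back to a subvariety of degree at most $d^{kc}$ with at least $d^{kN}$ preperiodic points. So the exponent $N/c$ in Corollary~\ref{cor:codim} is optimal too.
\end{example}

We deduce Theorem~\ref{thm:generic} from a result about a single one-parameter family. Define $\Gamma=(\Gamma_0,\dots,\Gamma_N)$ by
\[
\Gamma_0=X_0^d,\qquad \Gamma_1=X_N^d,\qquad \Gamma_j=X_jX_0^{d-1}-X_{j-1}^d\quad(2\leq j\leq N).
\]
These forms have no common zero in $\PP^N$ over any field. For $t\neq0$ we therefore have an endomorphism
\begin{equation}\label{eq:ft}
f_t=\bigl[\,\Gamma_0+\Gamma_N:\Gamma_1:\Gamma_2/t:\dots:\Gamma_N/t\,\bigr].
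\end{equation}

\begin{theorem}\label{thm:explicit}
Assume one of the following.
\begin{enumerate}
\item[(a)] The element $t\in\Omega$ is transcendental over the prime field, and $\kappa=4$.
\item[(b)] The field $\Omega$ has characteristic zero, $t$ is an integer with $|t|>16$, and $\kappa=4\log|t|/\log(|t|/16)$.
\end{enumerate}
Then every hypersurface of degree $D$ in $\PP^N$ contains at most $\kappa\,d^{N-1}D^N$ preperiodic points of $f_t$.
\end{theorem}

\begin{example}
Take $N=d=2$ and $t=2^{20}$, so that $\kappa=5$. A complex plane curve of degree $D$ contains at most $10D^2$ preperiodic points of
\[
[X_0:X_1:X_2]\longmapsto\bigl[X_0^2+X_0X_2-X_1^2:X_2^2:2^{-20}(X_0X_2-X_1^2)\bigr].
\]
\end{example}

For polynomial maps the factor $\kappa$ disappears. When $\Omega$ is given a non-archimedean absolute value, we write $\OO$ for its valuation ring and $\mm$ for the maximal ideal.

\begin{theorem}\label{thm:poly}
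\begin{enumerate}
\item[(a)] Give $\Omega$ a non-archimedean absolute value. Let $t_2,\dots,t_N$ be nonzero elements of $\mm$, and let $g_1,\dots,g_N\in\OO[x_1,\dots,x_N]$ have degree $d$ and satisfy
\[
g_1\equiv x_N^d,\qquad g_j\equiv x_j-x_{j-1}^d\quad(2\leq j\leq N)\pmod{\mm}.
\]
Then $f=(g_1,g_2/t_2,\dots,g_N/t_N)$ is regular, and every hypersurface of degree $D$ in $\Aff^N$ contains at most $d^{N-1}D^N$ points with bounded orbit. In particular it contains at most that many preperiodic points.
\item[(b)] The same bound on preperiodic points holds for every polynomial map $\Aff^N\to\Aff^N$ of degree $d$ whose coefficients are algebraically independent over the prime field.
\end{enumerate}
\end{theorem}

The bound in (a) is attained whenever $D$ is a power of $d$ (Example~\ref{ex:sharp}). For a $p$-adic absolute value the maps in (a) form an open set, and those defined over $\QQ$ are Zariski dense. Thus the conclusion of Conjecture~\ref{conj} holds, with an explicit $B$ and for all $D$ at once, for very general maps and for a Zariski dense set of maps over $\QQ$. We do not obtain a Zariski open set, so we do not prove the conjecture itself.

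Let us compare these results with earlier work. Gauthier and Taflin \cite{GT} prove Conjecture~\ref{conj} for the points lying outside an exceptional hypersurface that depends on $f$. Their theorem covers a Zariski open set of polynomial maps, and its constant, obtained through equidistribution, is not explicit. Dujardin, Favre and Ruggiero \cite{DFR} treat the qualitative problem for regular polynomial maps of the plane, under a hypothesis at infinity. For split maps of $(\PP^1)^N$ the qualitative problem was solved by Ghioca, Nguyen and Ye \cite{GNY}, and uniform versions are due to Ji and Yap \cite{JY} and to DeMarco and Mavraki \cite{DM}. Bounds of order $D^N$ are known for the isolated torsion points of hypersurfaces in tori, by Beukers and Smyth \cite{BS} for $N=2$ and by Mart\'inez \cite{Ma} in general. We know of no earlier explicit bound for a generic endomorphism.

The proofs rest on a kind of bad reduction under which the bounded orbits behave like those of a map of good reduction in \emph{one} variable. Give $\Omega$ a non-archimedean absolute value. We say that $f$ is \emph{of disc type} if there are a lift $F$ and a square matrix $C$ over $\OO$ such that $CF$ has coefficients in $\OO$ and
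\begin{equation}\label{eq:disc}
C\equiv\diag(1,1,0,\dots,0),\qquad CF\equiv\Gamma\pmod{\mm}.
\end{equation}
For instance, $f_t$ is of disc type when $|t|<1$. A point is \emph{integral} if it can be written as $[1:x_1:\dots:x_N]$ with all $x_j\in\OO$, and an orbit is integral if all of its points are. A \emph{preperiodic scheme} is a finite closed subscheme $Z\subset\PP^N$ with $f^m|_Z=f^n|_Z$ for some $m>n\geq0$.

\begin{dlem}
Let $f$ be of disc type, and let $Z\subset\PP^N$ be a finite closed subscheme which is reduced or preperiodic. Suppose that every point of $Z$ has an integral orbit and that $Z$ is contained in a hypersurface of degree $D$. Then
\[
\len Z\leq d^{N-1}D^N.
\]
\end{dlem}

This is enough for polynomial maps. For $f_t$, some preperiodic points fail to be integral at a given place. The product formula shows that each of them has an integral orbit at a definite share of the places dividing $t$.

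To state this, let $K=\FF(t)$ in case (a) of Theorem~\ref{thm:explicit}, where $\FF$ is the prime field, and let $K=\QQ$ in case (b). Give $K$ its usual absolute values, which satisfy the product formula. For a place $v$ of a finite extension $L/K$, let $|\cdot|_v$ be the absolute value extending one of these, and put $n_v=[L_v:K_v]$. Set
\[
S=\{v:|t|_v<1\},\qquad \omega_v=n_v\log|t|_v^{-1}\quad(v\in S).
\]
The set $S$ is finite and nonempty, and its places are non-archimedean.

\begin{ilem}
Let $t$ and $\kappa$ be as in Theorem~\ref{thm:explicit}, and let $P\in\PP^N(L)$ be preperiodic for $f_t$. Let $S(P)\subseteq S$ consist of the places at which the orbit of $P$ is integral. Then
\[
\sum_{v\in S(P)}\omega_v\geq\frac1\kappa\sum_{v\in S}\omega_v.
\]
\end{ilem}

Several ideas come from elsewhere. Confining special points to a small non-archimedean set and then counting in the residue field is the principle of Chabauty's method, made effective by Coleman \cite{Co}, and of Buium's bound for torsion points on curves \cite{Bu}. Products of coordinates of iterates were used as bases of spaces of forms by Baker and Rumely \cite{BR} and by Baker \cite{Ba}, and in higher dimension by Looper \cite{Lo}. Specializing a generic endomorphism to a well chosen one is central in \cite{F2}.

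We do not know the best constant in Theorem~\ref{thm:generic}. In characteristic zero it lies between $N$ and $4d^{N-1}$, by Example~\ref{ex:lower}.

\section{Expansions of forms along the iterates}

We write $\|\cdot\|$ for the maximum of the absolute values of the coordinates.

\begin{lemma}\label{lem:norm}
Let $X\in\Omega^{N+1}$.
\begin{enumerate}
\item[(i)] Suppose that the absolute value is non-archimedean and that $G$ is a tuple of forms of degree $d$ over $\OO$ with $G\equiv\Gamma\pmod\mm$. Then $\|G(X)\|=\|X\|^d$.
\item[(ii)] For any absolute value, $\|X\|^d\leq2^d\|\Gamma(X)\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), scale so that $\|X\|=1$ and use that $\Gamma$ has no nontrivial zero over the residue field. For (ii), write $\|\Gamma(X)\|=\gamma^d$. Then $|X_0|,|X_N|\leq\gamma$. If $j\geq2$ and $|X_j|\leq2\gamma$, then
\[
|X_{j-1}|^d\leq|X_j|\,|X_0|^{d-1}+\gamma^d\leq3\gamma^d\leq(2\gamma)^d.
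\]
Descending induction on $j$ gives $\|X\|\leq2\gamma$.
\end{proof}

In the rest of this section $F$ is a lift satisfying \eqref{eq:disc}. Let $F^k=(F^k_0,\dots,F^k_N)$ be its $k$-th iterate, with $F^0_j=X_j$. By a \emph{digit array of degree $D$} we mean a family of integers $a=(a_{k,j})_{k\geq0,\,0\leq j\leq N}$ such that
\[
0\leq a_{k,j}\leq d-1,\qquad \sum_{k\geq0}\sum_{j=0}^N a_{k,j}d^k=D.
\]
We attach to it a form of degree $D$ and an integer:
\[
E_a=\prod_{k\geq0}\prod_{j=0}^N\bigl(F^k_j\bigr)^{a_{k,j}},\qquad
w(a)=\sum_{k\geq0}\sum_{j=1}^N a_{k,j}\,d^{kN+j-1}.
\]
The digits $a_{k,0}$ do not appear in $w(a)$.

\begin{lemma}\label{lem:span}
The forms $E_a$, for $a$ of degree $D$, span the space of forms of degree $D$ over $\Omega$.
\end{lemma}

\begin{proof}
Call a monomial \emph{short} if all its exponents are less than $d$. Over the residue field, and modulo the ideal generated by $\Gamma$, we may replace $X_0^d$ and $X_N^d$ by $0$, and $X_{j-1}^d$ by $X_jX_0^{d-1}$ for $2\leq j\leq N$. The last operation keeps the degree and raises the exponent of $X_0$, so the process stops. Hence the short monomials span the quotient.

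By Nakayama's lemma in each degree, every form over $\OO$ is a linear combination of short monomials modulo the components of $CF$. These components lie in the ideal $(F_0,\dots,F_N)$ of $\Omega[X]$. By induction on the degree, every form $H$ of degree $D$ over $\Omega$ can therefore be written as
\[
H=\sum_{X^b\text{ short}}X^b\,H_b(F_0,\dots,F_N),
\]
where $H_b$ is zero or a form of degree $(D-\deg X^b)/d$.

The lemma is trivial for $D=0$. For $D\geq1$ each $H_b$ has degree less than $D$, so we may assume inductively that it is a linear combination of forms $E_{a'}$. Finally $X^b\cdot(E_{a'}\circ F)=E_a$, where $a_{0,j}=b_j$ and $a_{k+1,j}=a'_{k,j}$.
\end{proof}

\begin{lemma}\label{lem:weight}
On the digit arrays of degree $D$, the function $w$ is injective and bounded by $d^{N-1}D^N$.
\end{lemma}

\begin{proof}
Put $s_k=\sum_{j=1}^Na_{k,j}$. The $a_{k,j}$ with $j\geq1$ are the digits of $w(a)$ in base $d$. The $a_{k,0}$ are then the digits of $D-\sum_ks_kd^k$. This proves injectivity. As the $s_k$ are nonnegative integers,
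\[
w(a)\leq d^{N-1}\sum_ks_kd^{kN}\leq d^{N-1}\sum_k(s_kd^k)^N\leq d^{N-1}D^N.\qedhere
\]
\end{proof}

\section{Preperiodic schemes}\label{sec:schemes}

Let $f$ be any endomorphism of degree $d$, with lift $F$. For $m>n\geq0$, the subscheme on which $f^m=f^n$ is cut out by the forms
\begin{equation}\label{eq:minors}
F^m_iF^n_j-F^m_jF^n_i\qquad(0\leq i<j\leq N).
\end{equation}
It is finite, because on a curve the pullbacks of the hyperplane class by $f^m$ and $f^n$ have different degrees. In particular, preperiodic points are algebraic over any field of definition of $f$.

Every finite set of preperiodic points is a preperiodic scheme. We allow non-reduced schemes because distinct points can collide under specialization.

\begin{lemma}\label{lem:lattice}
Let $R$ be a valuation ring with fraction field $\Omega$, and let $A$ be a commutative $\Omega$-algebra of finite dimension $M$. An element of $A$ whose values at the points of $\Spec A$ lie in $R$ is integral over $R$. If finitely many such elements generate $A$ as an $\Omega$-algebra, then the $R$-algebra they generate is a free $R$-module of rank $M$.
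\end{lemma}

\begin{proof}
The eigenvalues of multiplication by an element are its values, so its characteristic polynomial has coefficients in $R$. The $R$-algebra in the statement is thus a finitely generated torsion-free module over a valuation ring, and so it is free. Its rank is $M$ because it spans $A$.
\end{proof}

\begin{lemma}\label{lem:special}
Let $f$ be generic of degree $d$ over $\Omega$. Let $g$ be any endomorphism of $\PP^N$ of degree $d$ over an algebraically closed field $\Omega'$ of the same characteristic. If $f$ has a preperiodic scheme of length $M$ contained in a hypersurface of degree $D$, then so does $g$.
\end{lemma}

\begin{proof}
Choose lifts $F$ of $f$ and $G$ of $g$ that have a coefficient equal to $1$ in the same position. Since $f$ is generic, there is a homomorphism to $\Omega'$, from the ring generated by the coefficients of $F$, which takes $F$ to $G$. By Chevalley's extension theorem it extends to a homomorphism $\psi\colon R\to\Omega'$, where $R$ is a valuation ring of $\Omega$ and $\ker\psi$ is its maximal ideal.

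Let $Z=\Spec A$ be the given scheme. Write each of its points with coordinates in $R$, one of which is a unit. The residue field of $R$ is algebraically closed, hence infinite, so some linear form $\ell$ over $R$ takes unit values at all these coordinate vectors. By Lemma~\ref{lem:lattice}, the functions $X_j/\ell\in A$ generate a free $R$-algebra $\Lambda$ of rank $M$. They embed $Z'=\Spec(\Lambda\otimes_R\Omega')$ in the chart $\psi(\ell)\neq0$ of $\PP^N_{\Omega'}$, as a subscheme of length $M$.

Since $\Lambda\subseteq A$, if a form $H$ over $R$ vanishes on $Z$, then $\psi(H)$ vanishes on $Z'$. Applied to the forms \eqref{eq:minors}, this shows that $Z'$ is preperiodic for $g$. Applied to the equation of the hypersurface, scaled to have coefficients in $R$ with one of them equal to $1$, it shows that $Z'$ lies in a hypersurface of degree $D$.
\end{proof}

\section{Proof of the Disc Lemma}

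\begin{proof}[Proof of the Disc Lemma]
Write $Z=\Spec A$ and $M=\dim_\Omega A$. For each $k\geq0$ the morphism $f^k|_Z$ lands in the chart $X_0\neq0$, so it is given by a vector
\[
x^{(k)}=\bigl(1,x^{(k)}_1,\dots,x^{(k)}_N\bigr)\in A^{N+1}.
\]
By hypothesis, the values of the $x^{(k)}_j$ at the points of $Z$ lie in $\OO$. Let $\Lambda\subseteq A$ be the $\OO$-algebra generated by all the $x^{(k)}_j$. By Lemma~\ref{lem:lattice} it is integral over $\OO$. Hence every maximal ideal of $\Lambda$ contains $\mm$, and the elements of $1+\mm\Lambda$ are units of $\Lambda$.

Only finitely many coefficients occur in \eqref{eq:disc}, so both congruences hold modulo some nonzero $\pi\in\mm$. Below, congruences in $\Lambda$ are taken modulo $\pi\Lambda$. Put $\tau=x^{(0)}_1$.

\smallskip
\noindent\textbf{Step 1: the coordinates are congruent to powers of $\tau$.}
We have $F(x^{(k)})=\lambda_kx^{(k+1)}$ for some $\lambda_k\in A^*$, and therefore
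\begin{equation}\label{eq:step}
(CF)(x^{(k)})=\lambda_k\,Cx^{(k+1)}.
\end{equation}
The zeroth components of $(CF)(x^{(k)})$ and of $Cx^{(k+1)}$ both lie in $1+\pi\Lambda$. It follows that $\lambda_k\in\Lambda$ and $\lambda_k\equiv1$. Now \eqref{eq:step} gives
\[
\Gamma(x^{(k)})\equiv\bigl(1,x^{(k+1)}_1,0,\dots,0\bigr),
\]
that is,
\[
x^{(k+1)}_1\equiv\bigl(x^{(k)}_N\bigr)^d,\qquad x^{(k)}_j\equiv\bigl(x^{(k)}_{j-1}\bigr)^d\quad(2\leq j\leq N).
\]
By induction,
\begin{equation}\label{eq:powers}
x^{(k)}_j\equiv\tau^{d^{kN+j-1}}\qquad(k\geq0,\ 1\leq j\leq N).
\end{equation}
In particular,
\begin{equation}\label{eq:mono}
\Lambda=\OO[\tau]+\pi\Lambda.
\end{equation}
The vector $F^k(x^{(0)})$ equals $x^{(k)}$ times a product of powers of $\lambda_0,\dots,\lambda_{k-1}$. So its entries lie in $\Lambda$, and $F^k(x^{(0)})\equiv x^{(k)}$. Together with \eqref{eq:powers}, this gives
\begin{equation}\label{eq:Ea}
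E_a(x^{(0)})\equiv\tau^{w(a)}
\end{equation}
for every digit array $a$.

\smallskip
\noindent\textbf{Step 2: $\Lambda$ is free of rank $M$.}
The entries of $x^{(0)}$ generate $A$ over $\Omega$. If $Z$ is preperiodic, there are only finitely many distinct vectors $x^{(k)}$, and Lemma~\ref{lem:lattice} applies.

If $Z$ is reduced, then $A=\Omega^M$ and $\Lambda\subseteq\OO^M$. Let $\Lambda_0$ be the $\OO$-algebra generated by the entries of $x^{(0)}$. It is free of rank $M$ by Lemma~\ref{lem:lattice}, so $\pi^r\OO^M\subseteq\Lambda_0$ for large $r$. Iterating \eqref{eq:mono}, we get $\Lambda\subseteq\Lambda_0+\pi^r\Lambda\subseteq\Lambda_0$. Thus $\Lambda=\Lambda_0$.

\smallskip
\noindent\textbf{Step 3: the count.}
By Step 2 and \eqref{eq:mono}, the algebra $\Lambda/\mm\Lambda$ has dimension $M$ over $\OO/\mm$ and is generated by the class $\bar\tau$. The minimal polynomial of $\bar\tau$ therefore has degree $M$.

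Let $H$ be a nonzero form of degree $D$ vanishing on $Z$. By Lemma~\ref{lem:span} we may write $H=\sum_ac_aE_a$, and after scaling $H$ we may assume that $\max_a|c_a|=1$. Reducing the equation $H(x^{(0)})=0$ and using \eqref{eq:Ea}, we obtain
\[
\sum_a\bar c_a\,\bar\tau^{\,w(a)}=0\quad\text{in }\Lambda/\mm\Lambda.
\]
By Lemma~\ref{lem:weight} the exponents are distinct and at most $d^{N-1}D^N$. So $\bar\tau$ is a root of a nonzero polynomial of degree at most $d^{N-1}D^N$, which proves that $M\leq d^{N-1}D^N$.
\end{proof}

\begin{remark}
By Step 2, \eqref{eq:mono} and Nakayama's lemma, $\Lambda=\OO[\tau]$. For two points $P,Q$ with integral orbits this gives, in affine coordinates,
\[
\|f^k(P)-f^k(Q)\|\leq|x_1(P)-x_1(Q)|\qquad(k\geq0).
\]
So $x_1$ embeds the set of such points isometrically in the unit disc, and $f$ does not expand distances on that set. This explains the name of the lemma.
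\end{remark}

\section{Proof of the Integrality Lemma}

Let $F$ be the lift of $f_t$ displayed in \eqref{eq:ft}. The equation $Y=F(X)$ is equivalent to
\[
\Gamma(X)=(Y_0-tY_N,\ Y_1,\ tY_2,\ \dots,\ tY_N).
\]
This exhibits the matrix $C$ required in \eqref{eq:disc} when $|t|<1$. In coordinates,
\begin{equation}\label{eq:rel}
X_0^d=Y_0-tY_N,\qquad X_N^d=Y_1,\qquad X_{j-1}^d=X_jX_0^{d-1}-tY_j
\end{equation}
for $2\leq j\leq N$. At a non-archimedean place $v$, Lemma~\ref{lem:norm}(i) gives
\begin{equation}\label{eq:growth}
\|X\|_v^d\leq\max(1,|t|_v)\,\|Y\|_v.
\end{equation}

\begin{proof}[Proof of the Integrality Lemma]
We first reduce to periodic points. Let $v\in S$, and write a non-integral point as $[X]$ with $\|X\|_v=1$ and $|X_0|_v<1$. Then $Y=F(X)$ satisfies $\|Y\|_v\geq1$ by \eqref{eq:growth}, and
\[
|Y_0|_v\leq\max\bigl(|X_0|_v^d,\ |t|_v|Y_N|_v\bigr)<\|Y\|_v.
\]
So the image of a non-integral point is non-integral. Hence $S(P)=S(f_t(P))$, and we may assume that $f_t^n(P)=P$ for some $n\geq1$.

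Passing to a finite extension of $L$ multiplies both sides of the desired inequality by the same factor. After such an extension we can scale a coordinate vector $X$ of $P$ so that $F^n(X)=X$. Put $X^{(k)}=F^k(X)$, with $k$ taken modulo $n$.

Some $\alpha=X^{(k)}_0$ is nonzero. Otherwise the first relation in \eqref{eq:rel} would give $X^{(k)}_N=0$ for all $k$. The third would then give $X^{(k)}_j=0$ for all $k$, successively for $j=N-1,\dots,1$, which is impossible.

We shall apply the product formula to $\alpha$. For each place $v$ of $L$ put
\[
a_v=\max_k|X^{(k)}_0|_v,\qquad m_v=\max_k\|X^{(k)}\|_v.
\]
The places with $|t|_v>1$ are those above the infinite place of $K$. At all of them $|t|_v$ has the same value $T$, and $\sum_{v\in S}\omega_v=[L:K]\log T$.

\smallskip
\noindent\textbf{Case 1: $|t|_v\leq1$.}
The place is non-archimedean, and \eqref{eq:growth} gives $m_v^d\leq m_v$. Thus $a_v\leq m_v\leq1$.

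\smallskip
\noindent\textbf{Case 2: $v\in S\setminus S(P)$.}
Here Case 1 can be improved. For some $k$ we have $|X^{(k)}_0|_v<\|X^{(k)}\|_v\leq1$. For every $k$, the first relation in \eqref{eq:rel} gives
\[
|X^{(k+1)}_0|_v\leq\max\bigl(|X^{(k)}_0|_v^d,\ |t|_v\bigr).
\]
Going around the cycle, we find that $a_v<1$ and $a_v\leq\max(a_v^d,|t|_v)$. Hence $a_v\leq|t|_v$.

\smallskip
\noindent\textbf{Case 3: $|t|_v=T$ and $K=\FF(t)$.}
By \eqref{eq:growth} we have $m_v^{d-1}\leq T$, so $m_v\leq T$. The second relation in \eqref{eq:rel} gives $|X^{(k)}_N|_v\leq T^{1/2}$ for all $k$. The first then gives $a_v^d\leq\max(a_v,T^{3/2})$. Therefore $a_v\leq T^{3/4}$.

\smallskip
\noindent\textbf{Case 4: $|t|_v=T$ and $K=\QQ$.}
By Lemma~\ref{lem:norm}(ii) we have $m_v^d\leq2^d(1+T)m_v$. So $m_v^{d-1}\leq2^{d+1}T$, and $m_v\leq8T$. The second relation in \eqref{eq:rel} gives $|X^{(k)}_N|_v\leq3T^{1/2}$ for all $k$, and the first gives
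\[
a_v^d\leq a_v+3T^{3/2}.
\]
If $a_v>2T^{3/4}$, then $a_v>16$, and $a_v^d-a_v\geq\frac34a_v^2>3T^{3/2}$, a contradiction. Therefore $a_v\leq2T^{3/4}$.

\smallskip
Put $\epsilon=0$ if $K=\FF(t)$, and $\epsilon=\log2/\log T$ if $K=\QQ$. The product formula and the four cases yield
\[
0=\sum_vn_v\log|\alpha|_v\leq-\sum_{v\in S\setminus S(P)}\omega_v+\Bigl(\frac34+\epsilon\Bigr)\sum_{v\in S}\omega_v.
\]
Hence $\sum_{v\in S(P)}\omega_v\geq(\frac14-\epsilon)\sum_{v\in S}\omega_v$. For both choices of $K$ we have $\frac14-\epsilon=1/\kappa$.
\end{proof}

\section{Proofs of the results on projective space}

We prove Theorem~\ref{thm:explicit} with multiplicities, since the specialization argument requires this.

\begin{proposition}\label{prop:length}
Let $t$ and $\kappa$ be as in Theorem~\ref{thm:explicit}. A preperiodic scheme of $f_t$ contained in a hypersurface of degree $D$ has length at most $\kappa\,d^{N-1}D^N$.
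\end{proposition}

\begin{proof}
Let $Z$ be such a scheme, and let $\mu_P$ be its length at a point $P$. As noted in Section~\ref{sec:schemes}, the points of $Z$ are defined over a finite extension $L$ of $K$ inside $\Omega$.

Let $v\in S$. Extend $|\cdot|_v$ to $\Omega$, first by the Gauss norm on a transcendence basis and then to the algebraic closure. For this absolute value $f_t$ is of disc type. The connected components of $Z$ supported at the points $P$ with $v\in S(P)$ form a preperiodic scheme, to which the Disc Lemma applies. Thus
\[
\sum_{P:\,v\in S(P)}\mu_P\leq d^{N-1}D^N.
\]
Multiply by $\omega_v$ and sum over $S$. By the Integrality Lemma,
\[
\frac{\len Z}{\kappa}\sum_{v\in S}\omega_v\leq\sum_P\mu_P\sum_{v\in S(P)}\omega_v\leq d^{N-1}D^N\sum_{v\in S}\omega_v.
\]
Since $\sum_{v\in S}\omega_v>0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
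Apply Proposition~\ref{prop:length} to an arbitrary finite set of preperiodic points on the hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Suppose that a hypersurface of degree $D$ contains $M$ distinct preperiodic points of $f$. Let $\FF$ be the prime field, let $t$ be an indeterminate, and let $\Omega'$ be an algebraic closure of $\FF(t)$. By Lemma~\ref{lem:special}, the map $f_t$ over $\Omega'$ has a preperiodic scheme of length $M$ contained in a hypersurface of degree $D$. Proposition~\ref{prop:length} gives $M\leq4d^{N-1}D^N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codim}]
Put $u=N-c$. By a theorem of Chardin \cite{Ch}, the restrictions of the forms of degree $D$ to a reduced projective variety of pure dimension $u$ and degree $\delta$ span a space of dimension at most $\delta\binom{D+u}{u}$. For $D=\lfloor N\delta^{1/c}\rfloor$ we have
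\[
\binom{D+N}{N}\Big/\binom{D+u}{u}=\prod_{i=u+1}^N\Bigl(1+\frac Di\Bigr)\geq\Bigl(1+\frac DN\Bigr)^c>\delta.
\]
So $Y$ lies in a hypersurface of degree $D\leq N\delta^{1/c}$, and Theorem~\ref{thm:generic} applies.
\end{proof}

\section{Regular polynomial endomorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
(a) Let $G_0=X_0^d$, and let $G_j$ be the homogenization of $g_j$ for $j\geq1$. Then $G\equiv\Gamma\pmod\mm$, so $G$ has no nontrivial zero by Lemma~\ref{lem:norm}(i). Put $C=\diag(1,1,t_2,\dots,t_N)$. Then $F=C^{-1}G$ is a lift of an endomorphism of disc type that extends $f$.

Let $x\in\Aff^N(\Omega)$ with $\|x\|>1$. By the same lemma,
\[
\max\bigl(1,\|f(x)\|\bigr)=\|F(1,x)\|\geq\|G(1,x)\|=\|x\|^d.
\]
Thus $\|f(x)\|\geq\|x\|^d$, and the orbit of $x$ is unbounded. So every bounded orbit is integral. The Disc Lemma, applied to finite reduced sets of points with bounded orbit, gives the assertion.

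(b) Write $f=(f_1,\dots,f_N)$. For $j\geq2$ let $1/t_j$ be the coefficient of $x_j$ in $f_j$, and put $g_j=t_jf_j$. Put $g_1=f_1$. Consider the elements $t_2,\dots,t_N$, the coefficients of $g_1-x_N^d$, and for each $j\geq2$ the coefficients of $g_j-(x_j-x_{j-1}^d)$ other than that of $x_j$, which is zero. They are algebraically independent over the prime field. On the rational function field that they generate, the order of vanishing at the origin defines an absolute value for which all of them have absolute value less than $1$. Extend it to $\Omega$ and apply (a).
\end{proof}

\begin{example}\label{ex:sharp}
Let $p$ be a prime and consider, over $\overline\QQ$, the map
\[
f(x_1,\dots,x_N)=\Bigl(x_N^d,\ \frac{x_2-x_1^d}{p},\ \dots,\ \frac{x_N-x_{N-1}^d}{p}\Bigr).
\]
It satisfies the hypotheses of Theorem~\ref{thm:poly}(a) for a $p$-adic absolute value. Fix $k\geq0$ and choose a preperiodic point $Q\in\Aff^N$ outside the branch locus of $f^{k+1}$. The set $f^{-(k+1)}(Q)$ consists of $d^{N(k+1)}$ preperiodic points. At each of them $x_N\circ f^k$ takes a value $c$ with $c^d=x_1(Q)$. Hence one of the hypersurfaces $x_N\circ f^k=c$, which have degree $D=d^k$, contains at least
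\[
d^{N(k+1)-1}=d^{N-1}D^N
\]
preperiodic points. By Theorem~\ref{thm:poly} it contains exactly that many.

In particular, the map $(x,y)\mapsto(y^2,(y-x^2)/p)$ has no three collinear preperiodic points in $\Aff^2$, and at most $2D^2$ on any affine curve of degree $D$. For $D$ a power of $2$, the construction in Example~\ref{ex:lower} shows that no regular quadratic map of the complex plane satisfies a smaller bound.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ba} M.~Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem{BR} M.~Baker and R.~Rumely, \emph{Equidistribution of small points, rational dynamics, and potential theory}, Ann. Inst. Fourier \textbf{56} (2006), 625--688.

\bibitem{BS} F.~Beukers and C.~J. Smyth, \emph{Cyclotomic points on curves}, Number Theory for the Millennium I, A K Peters, 2002, 67--85.

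\bibitem{Bu} A.~Buium, \emph{Geometry of $p$-jets}, Duke Math. J. \textbf{82} (1996), 349--367.

\bibitem{Ch} M.~Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France \textbf{117} (1989), 305--318.

\bibitem{Co} R.~F. Coleman, \emph{Effective Chabauty}, Duke Math. J. \textbf{52} (1985), 765--770.

\bibitem{DM} L.~DeMarco and N.~M. Mavraki, \emph{Dynamical relations on $\PP^1$, higher bifurcations, and arithmetic bigness}, arXiv:2610.40147.

\bibitem{DFR} R.~Dujardin, C.~Favre and M.~Ruggiero, \emph{On the dynamical Manin--Mumford conjecture for plane polynomial maps}, preprint, 2023.

\bibitem{F1} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem{F2} N.~Fakhruddin, \emph{The algebraic dynamics of generic endomorphisms of $\PP^n$}, Algebra Number Theory \textbf{8} (2014), 587--608.

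\bibitem{GT} T.~Gauthier and J.~Taflin, \emph{Sparsity and uniformity in dynamical Manin--Mumford problems}, arXiv:2610.15169.

\bibitem{GNY} D.~Ghioca, K.~D. Nguyen and H.~Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for endomorphisms of $(\PP^1)^n$}, Compos. Math. \textbf{154} (2018), 1441--1472.

\bibitem{GTZ} D.~Ghioca, T.~J. Tucker and S.~Zhang, \emph{Towards a dynamical Manin--Mumford conjecture}, Int. Math. Res. Not. (2011), 5109--5122.

\bibitem{JY} Z.~Ji and J.~W. Yap, \emph{Non-Archimedean rigidity and the uniform dynamical Manin--Mumford for $(\PP^1)^n$}, arXiv:2610.40152.

\bibitem{Lo} N.~R. Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, preprint, 2024.

\bibitem{Ma} C.~Mart\'inez, \emph{The number of maximal torsion cosets in subvarieties of tori}, J. Reine Angew. Math. \textbf{755} (2019), 103--126.

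\bibitem{Zh} S.~Zhang, \emph{Distributions in algebraic dynamics}, Surveys in Differential Geometry X, International Press, 2006, 381--430.

\end{thebibliography}

\end{document}
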